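# The Linear Boltzmann Equation for a Random Schrödinger Equation up to Stretched Exponential Times

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a quantum particle in $\mathbb R^d$, $d\ge2$, moving in a Gaussian random potential of strength $\lambda$. We prove that its averaged Wigner distribution follows the linear Boltzmann equation, with error $O(\lambda^c)$, at every time up to $\exp(\lambda^{-c})$. In particular, quantum diffusion holds on all polynomial time scales. The proof switches on the potential along a Brownian flow and uses no diagrammatic expansion.

## 1. Introduction

Wave propagation in a weak static random medium is modeled by
$$
i\partial_t\psi_t=H\psi_t,\qquad H=-\tfrac12\Delta+\lambda V\quad\text{on }L^2(\mathbb R^d),\quad d\ge2. \tag{1.1}
$$
Here $V$ is a centered real Gaussian field with $\mathbf E V(x)V(y)=\Phi(x-y)$, and $\widehat\Phi=R^2$ for a real radial Schwartz function $R\not\equiv0$. The mean free time is of order $1/\varepsilon$, where $\varepsilon=\lambda^2$. In the variables $(X,T)=(\varepsilon x,\varepsilon t)$ the phase space density should obey
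$$
\partial_TF+v\cdot\nabla_XF=\mathcal GF-\sigma_0F,\qquad \mathcal GF(v)=2\pi\int\widehat\Phi(v-v')F(v')\,\mu_{|v|}(dv'), \tag{1.2}
$$
with $\mu_{a}(dv')=(2\pi)^{-d}\delta(v'^2/2-a^2/2)\,dv'$ and $\sigma_0=\mathcal G1$. We ask for how long this remains true.

Spohn [S] derived (1.2) for small $T$, and Erdős and Yau [EY] for every fixed $T$. Erdős, Salmhofer and Yau [ESY] reached $T=\lambda^{-a}$ for a small $a>0$ in $d\ge3$, and obtained the heat equation there. Hernández [H] treated $d\ge2$, general data and non-Gaussian potentials, again for a small $a$. On the lattice, Black, Drogin and Hernández [BDH] proved time-averaged diffusive bounds with high probability for $a<2/13$ in $d=2$, $a<2/9$ in $d=3$, and $a<1/2$ in high dimensions; see also [F]. They raise the problem of reaching superpolynomial times.

More is known for random band matrices. Yau and Yin [YY] and Dubova et al. [DYYY1, DYYY2] proved diffusion of the resolvent on all polynomial scales. Lai and Yang [LY] reached exponential scales in $d=2$. For the lattice Anderson model with uniform disorder, two recent preprints announce absolutely continuous spectrum in $d\ge3$ [O1] and pure point spectrum in $d=2$ [O2]. They do not derive a transport equation.

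In this paper we extend the validity of (1.2) to $T\le\exp(\lambda^{-c})$, in every dimension $d\geq 2$ and without averaging in time.

Several ingredients come from earlier work. The Brownian flow of resolvents is that of [SW, DY, YY], and the equation for squared resolvent entries goes back to [EKYY]. The use of the Ward identity to cancel its growing mode follows [YY]. That such a flow can be closed using only two resolvents was shown for band matrices in [LY]. The role of the $L^4$ norm of the resolvent was identified in [BDH]. The three quantities we propagate (fourth moments of rows, the entrywise square of the resolvent, and the Laplacian given by the Ward identity) also drive the lattice construction of [O1]. Our contribution is to compare these objects with the Boltzmann resolvent in the continuum, at all scales, and to recover the dynamics at a fixed time.

### 1.2 Notations

We use Lebesgue measure, $\widehat\Phi(q)=\int e^{-iqx}\Phi(x)\,dx$, and the unitary Fourier transform for wave functions. We write $\langle x\rangle=1+|x|$ and $(f,g)=\int fg$. A function of $p$ also denotes the corresponding Fourier multiplier, and $H_0=p^2/2$. For an operator $X$, the symbol $\|X\|$ is its operator norm, while $\|X\|_2$ and $\|X\|_\infty$ are norms of its kernel. We put $X^\alpha(x)=X(x+\alpha,x)$.

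The Wigner transform $W$ of $\psi$ is defined by
$$
\widehat W(k,v)=\int e^{-ikx}W(x,v)\,dx=\overline{\widehat\psi(v-k/2)}\,\widehat\psi(v+k/2).
$$
Let $W^\varepsilon_T(X,v)=\varepsilon^{-d}W(X/\varepsilon,v)$ be the rescaled transform of $\psi_{T/\varepsilon}$. For a test function $J$ we set $J_r(X,v)=J(X/r,v)$.

### 1.3 Main Result

Let $v_*=\frac12\inf\{|q|:R(q)\ne0\}$. For $v\neq0$, the rate $\sigma_0(v)$ is positive exactly when $|v|>v_*$. If $R(0)\neq0$, then $v_*=0$.

**Theorem 1.1.** *Let $d\ge2$. There is $c=c(d)>0$ with the following property. Fix $v_*<v_1<v_2$, $A>0$ and $J\in\mathcal S(\mathbb R^{2d})$. Suppose that*
$$
\|\psi_0\|_2\le1,\qquad\|\varepsilon x\psi_0\|_2\le A,\qquad\operatorname{supp}\widehat\psi_0\subset\{v_1\le|v|\le v_2\},
$$
*and let $F_T$ solve (1.2) with $F_0=W_0^\varepsilon$. Then, for small $\lambda$,*
$$
\sup_{0\le T\le\exp(\lambda^{-c})}\ \sup_{r\ge1}\ \big|(J_r,\ \mathbf EW^\varepsilon_T-F_T)\big|\le C\lambda^c, \tag{1.3}
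$$
*where $C$ depends only on $d,R,v_1,v_2,A,J$.*

The choice $r=1$ is the kinetic scaling of [EY], and $r=\sqrt T$ is the diffusive scaling.

**Corollary 1.2.** *Let $\psi_0(x)=\varepsilon^{d/2}h(\varepsilon x)e^{iS(\varepsilon x)/\varepsilon}$, with $h,S$ Schwartz, $S$ real, and $|\nabla S|>v_*$ almost everywhere on $\{h\ne0\}$. If $T\to\infty$ and $T\le\exp(\lambda^{-c})$ as $\lambda\to0$, then*
$$
(J_{\sqrt T},\mathbf EW_T^\varepsilon)\to\int dX_0\,|h(X_0)|^2\int dX\,\frac{e^{-X^2/4D}}{(4\pi D)^{d/2}}\,J^\circ(X).
$$
*Here $\circ$ denotes the mean over the sphere $|v|=|\nabla S(X_0)|$, and $D=d^{-1}\big(v\cdot(\sigma_0-\mathcal G)^{-1}v\big)^\circ$.*

The proof also gives a stretched exponential lower bound on the localization length. In $d=2$ the earlier lattice bounds [SSW, BDH] are polynomial.

**Corollary 1.3.** *There is $\kappa>0$ such that the following holds for $H$ periodized on the torus of side $L=\exp(\lambda^{-\kappa})$. With probability at least $1-\exp(-\lambda^{-\kappa})$, every normalized eigenfunction with eigenvalue in $[v_1^2/2,v_2^2/2]$ satisfies $\|\psi\|_\infty^2\le C/L$.*

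In $d\ge3$ one expects (1.3) to hold for all $T\ge0$. We do not prove this: our argument needs the resolvent to be regular at every point of the torus, which limits its size. In $d=2$ diffusion is expected to end when $\log T$ is of order $\lambda^{-2}$. The range in (1.3) is then of the predicted type, but our exponent $c$ is small. Velocities $|v|\le v_*$, at which (1.2) has no collisions, are not treated.

## 2. Outline of the Proof

Put
$$
K=\lambda^{-\kappa},\qquad \delta=\lambda^{1/60},\qquad L=e^K,\qquad\Lambda=(\mathbb R/L\mathbb Z)^d,
$$
and let $\Lambda^*$ be the dual lattice. We write $a\lesssim b$ for $|a|\le Cb$, and $a\prec b$ for $|a|\le K^Cb$ with an exponent independent of $\kappa$. We fix $\kappa$ so small that each of the finitely many powers $K^C$ below is at most $\delta^{-1/2}$. An event holds *with overwhelming probability* (w.o.p.) if its complement has probability at most $Ce^{-cK^2}$.

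Until Section 6 we work on $\Lambda$. We fix $E_0=v_0^2/2$, with $v_0$ in a compact subset of $(v_*,\infty)$, and put $\Sigma=\{|v|=v_0\}$, $\mu=\mu_{v_0}$. All bounds are uniform in $v_0$.

### 2.1 The flow

Let $\widehat\phi=R$, and let $\phi_y$ be multiplication by the periodization of $\phi(\cdot-y)$. With a white noise $\mathsf w$ on $[0,\varepsilon]\times\Lambda$, set
$$
V_s=\int_0^s\!\!\int\phi_y\,\mathsf w(ds',dy),\qquad H_s=H_0+V_s\ \ (s>0),\qquad S[X]=\int\phi_yX\phi_y\,dy.
$$
Then $H_\varepsilon$ is the periodized Hamiltonian. The map $S$ multiplies a kernel by the periodization of $\Phi(x-y)$. Define the self-energy
$$
m(p)=(2\pi)^{-d}\int\frac{\widehat\Phi(p-q)\,dq}{q^2/2-E_0-i0}.
$$
The letter $m$ alone denotes its value on $\Sigma$, so that $2\operatorname{Im}m=\sigma_0>0$.

Fix $\eta\in[e^{-K},K\varepsilon]$ and let $\mathbf D=\{E+i\eta:|E-E_0|\le K\varepsilon\}$. For $z\in\mathbf D$ put
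$$
z_s=z+(\varepsilon-s)m,\qquad\eta_s=\operatorname{Im}z_s,\qquad G=G_s(z)=(H_s-z_s)^{-1}.
$$
Itô's formula gives
$$
dG=-G\,dV\,G+G\,(S[G]-m)\,G\,ds. \tag{2.1}
$$
We often use $\eta_s\prec\varepsilon$ and $\int_0^\varepsilon ds/\eta_s\lesssim K$.

Choose a smooth real radial $\chi$, supported in an annulus, with
$$
\chi=1\text{ on }\Sigma,\qquad\chi(p)^2\operatorname{Im}m(p)\le\operatorname{Im}m. \tag{2.2}
$$
A bump function times $(\operatorname{Im}m/\operatorname{Im}m(p))^{1/2}$ has these properties. Our basic object is the symmetric kernel $\Gamma=\Gamma_s(z)=\chi G\chi$.

### 2.2 The Boltzmann resolvent

For a function $F$ on $\Sigma$ write $F=F^\circ+F^\perp$, where $F^\circ$ is its mean. The next lemma is proved in the Appendix.

**Lemma 2.1.** *Let $0\le s\le\varepsilon$, $\operatorname{Re}\zeta>0$ and $\operatorname{Re}\zeta+s\gtrsim\varepsilon$. Put $M=1+|\zeta|/\varepsilon$, $Z=|\zeta|+\min(k^2/\varepsilon,\varepsilon)$ and $F=(\zeta+ik\cdot v+s(\sigma_0-\mathcal G))^{-1}g$.*

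1. *$\|F\|_2\lesssim M^3Z^{-1}\|g\|_2$ and $\|F^\perp\|_2\lesssim M^2(\varepsilon Z)^{-1/2}\|g\|_2$.*
2. *If $g=1$, then $|1-\zeta F^\circ|+\varepsilon|\zeta|\,\|F^\perp\|_2^2\lesssim M^6\min(1,k^2/(\varepsilon|\zeta|))$.*
3. *If $|k|\ge\varepsilon$, then $\|F\|_1\lesssim M^3(\varepsilon|k|)^{-1/2}\|g\|_\infty$.*

### 2.3 Products of two resolvents

For $z,z'\in\mathbf D$ let $\Gamma'=\overline{\Gamma_s(z')}$ and $\zeta_s=-i(z_s-\overline{z'_s})$. Thus $\partial_s\zeta_s=-\sigma_0$. For $\xi,\xi'\in\mathbb R^d$ let $\mathbf T^{\xi\xi'}$ be the operator with kernel
$$
t^{\xi\xi'}(x,y)=\Gamma(x+\xi,y+\xi')\,\Gamma'(x,y).
$$
Let $\mathbf T_+^{\xi\xi'}$ be defined in the same way without the complex conjugation.

We add one more index $*$. With $\rho^\xi(x)=\int t^{\xi0}(x,y)\,dy$, set
$$
\mathbf T^{\xi*}=\mathbf T^{\xi0}-\rho^\xi,\qquad\mathbf T^{*\xi}=\mathbf T^{0\xi}-\rho^\xi,\qquad\mathbf T^{**}=\mathbf T^{00}-\rho^0. \tag{2.3}
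$$
By the symmetry of $\Gamma$, every block has the form
$$
(f,\mathbf T^{ij}f')=\iint t^{\xi\xi'}(x,y)\,a(x,y)\,a'(x,y)\,dx\,dy, \tag{2.4}
$$
where $\xi,\xi'$ are $i,j$ with $*$ replaced by $0$. The weights are $a=f(x)$ for $i\ne*$ and $a=f(x)-f(y)$ for $i=*$, and $a'=f'(y)$ for $j\neq*$ and $a'=f'(y)-f'(x)$ for $j=*$. There is an extra factor $\frac12$ if $i=j=*$.

The deterministic counterparts are built from
$$
A_s=\zeta_s+v\cdot\nabla+s(\sigma_0-\mathcal G)\ \text{ on }L^2(\Lambda\times\Sigma),\qquad\mathcal E_\xi F=\int e^{i\xi v}F(\cdot,v)\,\mu(dv).
$$
We set
$$
\Theta^{\xi\xi'}f=2\pi\,\mathcal E_\xi A_s^{-1}(e^{-i\xi'v}f),\qquad\rho_\circ^\xi=2\pi\,\mathcal E_\xi1/\zeta_s,
$$
and define the starred blocks as in (2.3), using $\rho_\circ$. The transpose of $\Theta^{ij}$ is $\Theta^{ji}$, as the substitution $v\to-v$ shows.

Let $\ell_s=(\varepsilon\eta_s)^{-1/2}$ be the diffusion length. In terms of orthonormal Fourier coefficients, put
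$$
|g|_s^2=\sum_k\min(1,\ell_s^2k^2)\,|\widehat g(k)|^2.
$$
A *test vector* $\mathbf y$ consists of an $L^2(\Lambda)$-valued measure $y(d\xi)$ and a function $y^*$. Its norm is
$$
|\mathbf y|_s=\int\langle\xi\rangle^2\|y(d\xi)\|_2+|y^*|_s.
$$
We write $f\mathbf 1_i$ for $f$ placed at the index $i$. A family of blocks $\mathbf B$ is a bilinear form on test vectors, and $|\mathbf B|_s$ denotes its norm.

**Theorem 2.2.** *W.o.p., for all $s\in[0,\varepsilon]$ and $z,z'\in\mathbf D$,*
$$
\begin{gathered}
\|V_s\|_\infty\le\lambda K,\qquad\sup_y\|\Gamma_s(\cdot,y)\|_4\le\delta^3\eta_s^{-1/4},\qquad\|\Gamma_s-\Gamma_0\|_\infty\le\delta^4,\\
|\mathbf T-\Theta|_s\le\delta^2/\eta_s,\qquad|\mathbf T_+|_s\le\delta^2/\eta_s.
\end{gathered} \tag{2.5}
$$

Sections 3 and 4 show that the bounds (2.5) improve one another. The danger is that an error created at flow time $s$ may grow by a power of $\eta_s/\eta$, which is exponentially large. Three devices prevent this. A Nash inequality controls the $L^4$ norm. A change of unknown removes the linear drift of $\Gamma_s-\Gamma_0$. Finally, the slowly decaying mode of $A_s$ is placed in the index $*$, where only its gradient is seen.

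### 2.4 The evolution at a fixed time

Let $b(p)=\int e^{i\xi p}\check b(\xi)\,d\xi$ with $\int\langle\xi\rangle^2|\check b|\le1$. Put $O=e^{-ikx}b(p)$ and $U(t)=e^{-itH_\varepsilon}$. With normalized plane waves $e_p$, define
$$
a_t^\Lambda(k,p)=\mathbf E\langle U(t)e_{p-k/2},\,OU(t)e_{p+k/2}\rangle,\qquad a_t^B(k,\cdot)=e^{-t(ik\cdot v+\varepsilon(\sigma_0-\mathcal G))}b.
$$
Let $N=K^{1/100}$, $\mathcal S=\{p\in\Lambda^*:|p^2/2-E_0|\le\varepsilon\}$ and $v_p=v_0p/|p|$.

**Proposition 2.3.** *For $k\in2\Lambda^*$ with $|k|\le N\varepsilon$, and for $0\le t\le e^N/\varepsilon$,*
$$
\frac1{|\mathcal S|}\sum_{p\in\mathcal S}\big|a_t^\Lambda(k,p)-a_t^B(k,v_p)\big|\lesssim\frac1N.
$$

This is proved in Section 5. In Section 6 we remove the torus, and use rotation invariance to pass from this average over $p$ to the initial data of Theorem 1.1.

## 3. Estimates along the Flow

### 3.1 Norms of kernels

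An operator $B$ is *local* if $|Bf|\le\nu*|f|$ for a positive measure $\nu$ on $\mathbb R^d$. Let $\|B\|_{\rm loc}$ be the infimum of $\int\langle x\rangle^2d\nu$ over such $\nu$. This norm is submultiplicative, and
$$
\|S[X]\|_{\rm loc}\lesssim\|X\|_\infty,\qquad\|S[B]\|_{\rm loc}\lesssim\|B\|_{\rm loc}.
$$
The multipliers $\chi$, $m(p)$ and $\beta=(1-\chi)/(H_0-E_0)$ are local.

Let $\mathcal W_s$ be the set of weights
$$
a(x,y)=f_1(x)+f_2(y)+g(x)-g(y),\qquad\|f_1\|_2,\ \|f_2\|_2,\ |g|_s\le1,
$$
and define
$$
\|X\|_{(s)}=\eta_s\|X\|+\eta_s^{1/2}\sup_{a\in\mathcal W_s}\|a(x,y)X(x,y)\|_2.
$$
Every row and every column of $X$ has $L^2$ norm at most $\eta_s^{-1/2}\|X\|_{(s)}$.

**Lemma 3.1.** *Let $a,a'\in\mathcal W_s$.*

1. *$\|BX\|_{(s)}+\|XB\|_{(s)}\lesssim\|B\|_{\rm loc}\|X\|_{(s)}$.*
2. *$\|XY\|_{(s)}+\|XY\|_\infty\lesssim\eta_s^{-1}\|X\|_{(s)}\|Y\|_{(s)}$.*
3. *$\iiint|aa'|(x,y)\,|X_1(x,w)X_2(x,w)X_3(w,y)X_4(w,y)|\lesssim\eta_s^{-2}\prod_i\|X_i\|_{(s)}$.*
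4. *One can write $a=a_1(x)+a_2(y)$, where each $a_i$ is the sum of a function with $L^2$ norm $\lesssim1$ and a function with sup norm $\prec(\varepsilon\eta_s)^{1/2}$.*

*Proof.* Part 1 follows from $\|g(\cdot+\xi)-g\|_2\lesssim\langle\xi\rangle|g|_s$. For parts 2 and 3, write $a(x,y)=a^L(x,w)+a^R(w,y)$ with $a^L,a^R\in\mathcal W_s$, do the same for $a'$, and use the Schwarz inequality. For part 4, drop the mean of $g$ and split it at $|k|=1/\ell_s$. Since $d\ge2$, the low frequency part has squared sup norm at most
$$
|\Lambda|^{-1}\sum_{0<|k|\le1/\ell_s}(\ell_sk)^{-2}\lesssim K\ell_s^{-2}.\qquad\square
$$

### 3.2 The stopping time

The following initial bounds are proved in the Appendix. Let $\Gamma_*$ be the convolution kernel on $\mathbb R^d$ of $\chi^2/(H_0-E_0-i0)$. Note that $\operatorname{Im}\Gamma_*(\alpha)=\pi\mathcal E_\alpha1$.

**Lemma 3.2.** *At $s=0$,*
$$
|\Gamma_0(x+\alpha,x)-\Gamma_*(\alpha)|\lesssim\lambda\langle\alpha\rangle^2,\qquad\|\Gamma_0\|_\infty+\|\Gamma_0(\cdot,y)\|_4\prec1,\qquad|\mathbf T-\Theta|_0+|\mathbf T_+|_0\prec\delta^4/\varepsilon.
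$$

Thus (2.5) holds strictly at $s=0$. Let $\tau$ be the last time in $[0,\varepsilon]$ up to which (2.5) holds for all $z,z'$, taken to be the first time that one of these bounds is attained, or $\varepsilon$ if there is none. In Sections 3 and 4 we assume $s\le\tau$, and stochastic integrals are stopped at $\tau$.

Write $\tilde\Gamma=\chi G$, so that $\tilde\Gamma^t=G\chi$. By (2.1),
$$
d\Gamma=\int\Gamma_y\,\mathsf w(ds,dy)+\mathfrak d\,ds,\qquad\Gamma_y=-\tilde\Gamma\phi_y\tilde\Gamma^t,\qquad\mathfrak d=\tilde\Gamma(S[G]-m)\tilde\Gamma^t.
$$

**Lemma 3.3.** *For $s\le\tau$, and for $n(p)$ equal to $m(p)-m$ or its imaginary part,*
$$
\|\Gamma\|_{(s)}\prec1,\qquad\|\tilde\Gamma-\Gamma\|_{(s)}+\|\tilde\Gamma n\|_{(s)}\prec\lambda, \tag{3.1}
$$
$$
\big\|S[G]-m(p)-S[\Gamma-\Gamma_0]\big\|_{\rm loc}\prec\lambda, \tag{3.2}
$$
$$
\|\mathfrak d\|_{(s)}+\|\mathfrak d\|_\infty\prec\delta^4/\eta_s,\qquad\big\|\mathfrak d-\Gamma S[\Gamma-\Gamma_0]\Gamma\big\|_\infty\prec\lambda/\eta_s, \tag{3.3}
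$$
$$
\|\rho^\alpha-\rho_\circ^\alpha\|_\infty\prec\langle\alpha\rangle^2\delta^4/\eta_s, \tag{3.4}
$$
$$
\|\tilde\Gamma(x,\cdot)\|_4\prec\delta^3\eta_s^{-1/4},\qquad\int|\tilde\Gamma(x,w)|^2\,|(\tilde\Gamma^tf)(w)|^2\,dw\prec\delta^6\eta_s^{-2}\|f\|_2^2. \tag{3.5}
$$

*Proof.* The Ward identity $\tilde\Gamma\tilde\Gamma^*=\operatorname{Im}\Gamma/\eta_s$ shows that the rows of $\tilde\Gamma$ and $\Gamma$ have $L^2$ norm $\lesssim\eta_s^{-1/2}$. For $z'=z$,
$$
\|(g(x)-g(y))\Gamma\|_2^2=-2(\bar g,\mathbf T^{**}g).
$$
This is $\prec|g|_s^2/\eta_s$ by (2.5) and Lemma 2.1(2). Hence $\|\Gamma\|_{(s)}\prec1$.

Put $\tilde V=V_s+E_0-z_s=O(\lambda K)$. From $(H_0-E_0)G=1-\tilde VG$ and its transpose we obtain
$$
\tilde\Gamma=(\Gamma+\chi\beta)(1+\tilde V\beta)^{-1},\qquad G=(1+\beta\tilde V)^{-1}(\tilde\Gamma+\beta). \tag{3.6}
$$
Both inverses differ from $1$ by local operators of norm $\prec\lambda$. Also $\|\chi\beta\|_{(s)}\lesssim\eta_s^{1/2}\prec\lambda$. This gives the bound on $\tilde\Gamma-\Gamma$ and the first part of (3.5). Since $n=(H_0-E_0)n_1$ with $n_1$ local, we have $\tilde\Gamma n=(\chi-\tilde\Gamma\tilde V)n_1$, which completes (3.1).

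By (3.6), $G-(\Gamma+\chi\beta+\beta)$ is the sum of a bounded kernel and a local operator, both of size $\prec\lambda$. Moreover $\Gamma_*+\chi\beta+\beta=(H_0-E_0-i0)^{-1}$ on $\mathbb R^d$, and multiplying this kernel by $\Phi$ gives $m(p)$. So Lemma 3.2 implies (3.2), and Lemma 3.1 then gives (3.3).

Next, $\rho^\alpha=(\Gamma\Gamma')^\alpha$. Up to an error $\prec\lambda/\eta_s$ in sup norm,
$$
\Gamma\Gamma'=\chi G_s(z)G_s(z')^*\chi=(\Gamma-\Gamma')/(i\zeta_s).
$$
This gives (3.4). Finally, $\tilde\Gamma^t$ maps $L^2$ to $L^2$ with norm $\lesssim\eta_s^{-1}$, and to $L^\infty$ with norm $\prec\eta_s^{-1/2}$. It therefore maps $L^2$ to $L^4$ with norm $\prec\eta_s^{-3/4}$, and Hölder's inequality completes (3.5). $\square$

### 3.3 Martingales

By Young's inequality, for scalar or vector valued $f$,
$$
\int\Big|\int\phi_y(w)f(w)\,dw\Big|^2dy\lesssim\int|f(w)|^2dw. \tag{3.7}
$$
So in every quadratic variation we may replace $\phi_y$ by a point evaluation.

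**Lemma 3.4.** *Let $\mathcal M=\int_0^u\!\int b_{s,y}\,\mathsf w(ds,dy)$ with $b$ predictable, and let $q_s$ be deterministic. Suppose that one of the following holds.*

- *$\mathcal M$ is a matrix of size at most $e^{CK}$, and $\|\int b^*b\,dy\|+\|\int bb^*dy\|\le q_s$.*
- *$\mathcal M$ takes values in $L^4(\Lambda)$, and $\|\int|b_{s,y}|^2dy\|_2\le q_s$.*

*Then w.o.p. the operator norm, respectively the $L^4$ norm, of $\mathcal M$ is $\lesssim K(\int_0^uq_s\,ds)^{1/2}$.*

*Proof.* In the first case pass to the Hermitian dilation and put $m_j=\mathbf E\operatorname{Tr}\mathcal M^{2j}$. In the second put $m_j=\mathbf E\|\mathcal M\|_4^{2j}$. Itô's formula gives $m_j'\le Cj^2q_sm_{j-1}$. For matrices this uses $|\operatorname{Tr}\mathcal M^ib\mathcal M^{2j-2-i}b|\le\operatorname{Tr}\mathcal M^{2j-2}b^2$, and in $L^4$ it uses Hölder's inequality. Hence $m_j\le e^{CK}(Cj\int q_s)^j$. Apply Markov's inequality with $j=\lceil K^2\rceil$. $\square$

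## 4. Proof of Theorem 2.2

Fix a flow time $u$ and all other parameters. We improve the last four bounds in (2.5), w.o.p. on the event $\{u\le\tau\}$.

### 4.1 The $L^4$ norm

We use Nash's frequency splitting [N]. Take $z'=z$. For $|k|\ge\lambda^{-1/2}/\ell_s$, Lemma 2.1(1) and (3) give $\Theta^{00}(k)\prec\lambda^{1/4}/\eta_s$. For smaller $k$ we have $\Theta^{00}(k)\prec1/\eta_s$. The projection onto these low frequencies maps $L^1$ to $L^2$ with norm
$$
\lesssim(\lambda^{-1/2}/\ell_s)^{d/2}\le(\lambda\eta_s)^{1/2}.
$$
The kernel $|\tilde\Gamma-\Gamma|^2$ has operator norm $\prec\lambda^2/\eta_s$ by Schur's test. Combining these facts with (2.5), we get for $h\ge0$
$$
\Big\|\int|\tilde\Gamma(\cdot,w)|^2h(w)\,dw\Big\|_2\prec\eta_s^{-1}\Big(\delta^2\|h\|_2+(\lambda\eta_s)^{1/2}\|h\|_1\Big).
$$

Take $h=|\tilde\Gamma(y,\cdot)|^2$. Then $\|h\|_1\lesssim\eta_s^{-1}$ and $\|h\|_2\prec\delta^6\eta_s^{-1/2}$. By (3.7), the martingale part of $\Gamma(\cdot,y)$ satisfies Lemma 3.4 with $q_s\prec\delta^8\eta_s^{-3/2}$. Interpolating the two bounds on $\mathfrak d$ in (3.3) gives $\|\mathfrak d(\cdot,y)\|_4\prec\delta^4\eta_s^{-5/4}$. Together with Lemma 3.2,
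$$
\|\Gamma_u(\cdot,y)\|_4\prec\delta^4\eta_u^{-1/4}. \tag{4.1}
$$

### 4.2 The entries

Consider the finite dimensional space of kernels with both frequencies in $\operatorname{supp}\chi$, equipped with the sup norm. On it define
$$
\mathcal QX=\Gamma S[X]\Gamma,\qquad\gamma=\eta_s/\operatorname{Im}m,\qquad\mathcal P=\gamma\mathcal Q.
$$
The map $1-\mathcal P$ is a random version of the stability operator of the matrix Dyson equation [AEK].

**Lemma 4.1.** *For $s\le\tau$ we have $\|(1-\mathcal P)^{-1}\|\prec1$.*

*Proof.* We have $\mathcal P^{n+1}X=\gamma\tilde\Gamma B_n\tilde\Gamma^t$, where
$$
B_0=\chi S[X]\chi,\qquad B_{n+1}=\gamma\,\chi S[\tilde\Gamma B_n\tilde\Gamma^t]\chi.
$$
Apply the Schwarz inequality to the integral defining $S$, and then the Ward identity. This gives
$$
\|B_{n+1}\|\le\frac{\|\chi S[\operatorname{Im}\Gamma]\chi\|}{\operatorname{Im}m}\,\|B_n\|\le(1+C\delta^4)\|B_n\|.
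$$
The last step uses $S[\operatorname{Im}\Gamma]=\operatorname{Im}m(p)+O(\delta^4)$ and (2.2). Hence $\|\mathcal P^n\|\lesssim1$ for $n\le K^2$.

On the other hand, $(\mathcal QX)^\xi=\int\Phi(\alpha)\mathbf T_+^{\xi\alpha}X^\alpha d\alpha$. So $\mathcal P$ has norm $\lesssim\delta^2$ with respect to $\sup_\xi\langle\xi\rangle^{-2}\|X^\xi\|_2$. This norm of $X$ is at most $e^{CK}\|X\|_\infty$, and it bounds $e^{-CK}\|\mathcal PX\|_\infty$. Thus $\|\mathcal P^n\|\le e^{CK}2^{-n}$, and we sum the Neumann series. $\square$

By duality, the same bound holds for kernels with values in a Hilbert space. Put
$$
Z=(1-\mathcal P)^{-1}(\Gamma-\Gamma_0),\qquad\|Z\|_\infty\prec\delta^4.
$$
Since $d\gamma=-ds$, Itô's formula and Lemma 3.3 give
$$
d\mathcal P=\int\mathcal P_y\,\mathsf w(ds,dy)+(-\mathcal Q+\gamma\mathcal Q^2+\mathcal R)\,ds,
$$
where $\|\mathcal R\|\prec\delta^4/\eta_s$ and $\mathcal P_yX=\gamma(\Gamma_yS[X]\Gamma+\Gamma S[X]\Gamma_y)$. Differentiating the definition of $Z$ yields
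$$
(1-\mathcal P)\,dZ=d\Gamma+d\mathcal P\,Z+d\mathcal P\,dZ.
$$

The martingale coefficient of $Z$ is $Z_y=(1-\mathcal P)^{-1}(\Gamma_y+\mathcal P_yZ)$. By (3.7) and (3.5), uniformly in the arguments of the kernels,
$$
\int|\Gamma_y|^2dy\prec\frac{\delta^{12}}{\eta_s},\qquad\int|\mathcal P_yZ|^2dy\prec\frac{\delta^{14}}{\eta_s},\qquad\int|Z_y|^2dy\prec\frac{\delta^{12}}{\eta_s}.
$$
We also have $\iint|\Gamma_y(x,w)|^2dy\,dw\prec\eta_s^{-2}$. The Schwarz inequality, first in $y$ and then in the internal position, gives
$$
\Big\|\int\mathcal P_yZ_y\,dy\Big\|_\infty\prec\gamma\cdot\eta_s^{-1}\cdot\delta^6\eta_s^{-1/2}\cdot\eta_s^{-1/2}\prec\delta^6/\eta_s.
$$

By (3.3), the main part of the remaining drift is
$$
\mathcal Q(1-\mathcal P)Z+(-\mathcal Q+\gamma\mathcal Q^2)Z=0,
$$
and the rest is $\prec\delta^8/\eta_s$. Since $Z_0=0$, Lemma 3.4 gives $Z_u(x,y)\prec\delta^6$. The grid argument of Section 4.4 makes this uniform in $x,y$. Applying $1-\mathcal P$, we conclude
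$$
\|\Gamma_u-\Gamma_0\|_\infty\prec\delta^6. \tag{4.2}
$$

### 4.3 The operators $\mathbf T$ and $\mathbf T_+$

Write $(\mathbf B\Phi\mathbf B')^{ij}=\int\Phi(\alpha)\mathbf B^{i\alpha}\mathbf B'^{\alpha j}d\alpha$. Let $P_*$ be the projection onto the index $*$.

**Lemma 4.2.** *For $s\le\tau$,*
$$
d\mathbf T=\Big(\mathbf T\Phi\mathbf T+\frac{\sigma_0}{\zeta_s}(P_*\mathbf T+\mathbf TP_*)+\mathbf R\Big)ds+\int\mathbf b_y\,\mathsf w(ds,dy), \tag{4.3}
$$
*where $|\mathbf R|_s\prec\delta^4\eta_s^{-2}$. If $f\mathbf 1_i$ and $f'\mathbf 1_j$ have norm at most one, then*
$$
\int\sup_f|(f,\mathbf b_y^{ij}f')|^2dy\prec\delta^6\eta_s^{-3}, \tag{4.4}
$$
*and the same holds with $f$ and $f'$ exchanged. These statements also hold for $\mathbf T_+$, which has no starred blocks. The family $\Theta$ solves (4.3) with $\mathbf R=\mathbf b=0$.*

*Proof.* Differentiate (2.4). The shifts cost factors $\langle\xi\rangle^2\langle\xi'\rangle^2$ by Lemma 3.1(1). These are absorbed by the norms of the test vectors, so we omit them. The terms containing $\mathfrak d$ are $\prec\delta^4\eta_s^{-2}$, by the Schwarz inequality and (3.3).

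In the second order Itô term we replace each $\tilde\Gamma$ by $\Gamma$. By Lemma 3.1(3) the error is $\prec\lambda\eta_s^{-2}$. What remains is
$$
\int d\alpha\,\Phi(\alpha)\iiint t^{\xi\alpha}(x,w)\,t^{\alpha\xi'}(w,y)\,(aa')(x,y)\,dw\,dx\,dy.
$$
For unstarred blocks this is $\mathbf T\Phi\mathbf T$. For starred blocks, split each difference as
$$
f(y)-f(x)=(f(y)-f(w))+(f(w)-f(x)).
$$
The terms in which $a$ depends on $(x,w)$ and $a'$ on $(w,y)$, or conversely, give $\mathbf T\Phi\mathbf T$.

In each other term one outer variable integrates to $\rho^\alpha(w)$. We replace this by $\rho^\alpha_\circ$ using (3.4). The $\alpha$ integral then multiplies the shifted factor $\Gamma$ by
$$
\int\Phi(\alpha)\rho_\circ^\alpha e^{-i\alpha p}d\alpha=2\operatorname{Im}m(p)/\zeta_s.
$$
By (3.1) we may replace this multiplier by $\sigma_0/\zeta_s$. Each star produces one such term, and (4.3) follows.

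For (4.4), attach $a'$ to the factor that is not differentiated. This gives a kernel $Y$ with $\|Y\|_2\prec\eta_s^{-1/2}$. By (3.7) and Lemma 3.1(4), up to shifts, conjugation and transposition, we must bound
$$
\int dw\,\sup_{a_1}\Big|\int a_1(x)\,\tilde\Gamma(x,w)\,(Y\tilde\Gamma)(x,w)\,dx\Big|^2.
$$
For $\|a_1\|_2\lesssim1$, apply the second part of (3.5) to each row of $Y$. This gives $\delta^6\eta_s^{-2}\|Y\|_2^2$. For $\|a_1\|_\infty^2\prec\varepsilon\eta_s$, the Schwarz inequality gives $\varepsilon\|Y\tilde\Gamma\|_2^2\lesssim\varepsilon\eta_s^{-2}\|Y\|_2^2$. This proves (4.4).

Finally,
$$
\partial_sA_s=-\mathcal G,\qquad\mathcal G=2\pi\int\Phi(\alpha)e^{-i\alpha v}\mathcal E_\alpha\,d\alpha,\qquad\mathcal G1=\sigma_0.
$$
The first two identities give the equation for $\Theta^{\xi\xi'}$. The third gives $\int\Phi(\alpha)\Theta^{\xi\alpha}\rho_\circ^\alpha d\alpha=(\sigma_0/\zeta_s)\Theta^{\xi0}$. Together with $\partial_s\rho_\circ=(\sigma_0/\zeta_s)\rho_\circ$, this yields the equations for the starred blocks. $\square$

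Let $\mathbf B=\mathbf T-\Theta$. We bound $\mathbf B_u(\mathbf x,\mathbf y)$ for $\mathbf x,\mathbf y$ concentrated at single indices.

**Test vectors.** Let $\mathbf y=f\mathbf 1_j$, and let $\xi'$ be $j$ with $*$ replaced by $0$. Put $F=A_u^{-1}(e^{-i\xi'v}f)$ and
$$
\mathbf y_s=f\mathbf 1_{\xi'}-\zeta_uF^\circ\mathbf 1_0+2\pi(u-s)\,\Phi(\alpha)\,\mathcal E_\alpha F^\perp\,d\alpha+\zeta_sF^\circ\mathbf 1_*.
$$
Since $A_s=A_u+(u-s)\mathcal G$ and $\zeta_s-\zeta_u=(u-s)\sigma_0$,
$$
(\Theta_s\mathbf y_s)^\alpha=2\pi\mathcal E_\alpha A_s^{-1}\big(A_uF+(u-s)\mathcal GF\big)-2\pi\mathcal E_\alpha F^\circ=2\pi\mathcal E_\alpha F^\perp.
$$
Hence $\mathbf y_s$ solves the linearized backward equation
$$
-\partial_s\mathbf y_s=\Phi\Theta_s\mathbf y_s+(\sigma_0/\zeta_s)P_*\mathbf y_s. \tag{4.5}
$$

We claim that
$$
|\mathbf y_s|_s\prec(\eta_s/\eta_u)^{1/2}\,|\mathbf y|_u. \tag{4.6}
$$
The first two terms of $\mathbf y_s$ are $\prec|\mathbf y|_u$, by Lemma 2.1(1) if $j\ne*$ and by Lemma 2.1(2) if $j=*$. The same parts of that lemma bound the third term by $\eta_s(\varepsilon\eta_u)^{-1/2}|\mathbf y|_u$, and $\eta_s\prec\varepsilon$. For the last term we need
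$$
\frac{|\zeta_s|\min(1,\ell_s|k|)}{|\zeta_u|+\min(k^2/\varepsilon,\varepsilon)}\prec\Big(\frac{\eta_s}{\eta_u}\Big)^{1/2}\min(1,\ell_u|k|).
$$
If $\ell_u|k|\le1$, this follows from $|\zeta_s/\zeta_u|\le\eta_s/\eta_u$. If $1/\ell_u\le|k|\le\varepsilon$, use $|\zeta_s|\le|\zeta_u|+2\eta_s$ and $\eta_u+k^2/\varepsilon\ge|k|(\eta_u/\varepsilon)^{1/2}$. If $|k|\geq\varepsilon$, use $|\zeta_s|\prec\varepsilon$. This proves (4.6).

At the final time, $\mathbf y_u-\mathbf y=h(\mathbf 1_*-\mathbf 1_0)$ with $\|h\|_2\prec|\mathbf y|_u$. Now
$$
\mathbf B^{\xi*}-\mathbf B^{\xi0}=\rho_\circ^\xi-\rho^\xi,\qquad\mathbf B^{**}=\mathbf B^{*0}.
$$
So by (3.4), replacing $\mathbf y$ by $\mathbf y_u$ costs only $\prec\delta^4/\eta_u$ for unit vectors.

**Integration of the flow.** Define $\mathbf x_s$ in the same way. By (4.5) and the symmetry of $\Theta$, all terms linear in $\mathbf B$ cancel:
$$
\mathbf B_u(\mathbf x_u,\mathbf y_u)=\mathbf B_0(\mathbf x_0,\mathbf y_0)+\int_0^u(\mathbf B\Phi\mathbf B+\mathbf R)(\mathbf x_s,\mathbf y_s)\,ds+\int_0^u\!\!\int\mathbf b_y(\mathbf x_s,\mathbf y_s)\,\mathsf w(ds,dy).
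$$
By Lemma 3.2, (2.5) and (4.6), the first two terms are bounded, for unit vectors, by
$$
K^C\Big(\frac{\delta^4}{\eta_u}+\int_0^u\frac{\eta_s}{\eta_u}\,\frac{\delta^4}{\eta_s^2}\,ds\Big)\prec\frac{\delta^4}{\eta_u}.
$$

Let $k_0=1+2\max\{|p|:p\in\operatorname{supp}\chi\}$. For test functions with frequencies at most $k_0$, the last term is a matrix martingale of size at most $e^{CK}$. The bounds leading to (4.6) hold pointwise in $\alpha$, with the factor $|\Phi(\alpha)|$. So (4.4) and Minkowski's inequality allow us to apply Lemma 3.4 with $q_s\prec(\eta_s/\eta_u)^2\delta^6\eta_s^{-3}$. The martingale is therefore $\prec\delta^3/\eta_u$.

If $f$ has only frequencies above $k_0$, then $\mathbf T^{\xi\xi'}f=0$, and $\Theta^{\xi\xi'}f$ is bounded by Lemma 2.1(3). The remaining terms $(\rho-\rho_\circ)f$ are bounded by (3.4). They have frequencies at least $1$, where $|\cdot|_u$ is the $L^2$ norm. So high frequencies contribute $\prec\delta^4/\eta_u$.

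For $\mathbf T_+$ we integrate (4.3) with constant test vectors. Altogether,
$$
|\mathbf T-\Theta|_u+|\mathbf T_+|_u\prec\delta^3/\eta_u. \tag{4.7}
$$

### 4.4 Conclusion

The Gaussian tail bound gives $\sup_s\|V_s\|_\infty\le\lambda K/2$ w.o.p. All other quantities in (2.5) are Lipschitz, with constant $e^{CK}$, in $s$, in $V_s\in L^\infty$, and in $z,z'$, the positions and the shifts. Shifts larger than $e^{CK}$ are irrelevant because of their weights.

Take a grid of mesh $h=e^{-C'K}$ in these parameters, with $C'$ large. It has $e^{O(K)}$ points, and w.o.p. $V_s$ varies by at most $h^{1/4}$ between neighboring times. So (4.1), (4.2) and (4.7) hold w.o.p. simultaneously for all parameters and all $u\le\tau$. They are strictly stronger than (2.5). By continuity, $\tau=\varepsilon$ w.o.p., and Theorem 2.2 follows. $\square$

*Proof of Corollary 1.3.* Cover the energy interval by $O(1/\varepsilon)$ windows $\mathbf D$, with $\eta=1/L$. If $H_\varepsilon\psi=E\psi$, then
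$$
|\chi\psi(x)|^2\le\eta\operatorname{Im}\Gamma_\varepsilon(E+i\eta)(x,x)\lesssim\eta.
$$
Moreover, $\psi=(1+\beta(V_\varepsilon+E_0-E))^{-1}\chi\psi$, and this inverse is local. $\square$

## 5. The Evolution at a Fixed Time

We prove Proposition 2.3. Choose $c_p$ with $|c_p|=1/|\mathcal S|$ so that the sum to be estimated equals $f(t)-f^B(t)$, where
$$
f(t')=\sum_pc_pa_{t'}^\Lambda(k,p),\qquad f^B(t')=\sum_pc_pa^B_{t'}(k,v_p).
$$
Then
$$
f(t')=\mathbf E\operatorname{Tr}\big(OU(t')YU(t')^*\big),\qquad Y=\sum_pc_p|e_{p+k/2}\rangle\langle e_{p-k/2}|.
$$
The trace norm of $Y$ is at most one. Also $Y=\chi Y_1\chi$ with $\|Y_1\|\lesssim(\varepsilon|\Lambda|)^{-1}$.

We take $\eta=(t+1/\varepsilon)^{-1}$, and use Theorem 2.2 for this and a few larger values of $\eta$. The integrands below are bounded deterministically by $e^{CK}$. Hence the exceptional event does not affect expectations. We write $H=H_\varepsilon$.

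**Lemma 5.1.** *For $e=e_{p\pm k/2}$ with $p\in\mathcal S$, and for $\varepsilon\le w\le K\varepsilon$,*
$$
\mathbf E\Big\langle e,\frac{(H-E_0)^2}{(H-E_0)^2+w^2}\,e\Big\rangle\lesssim\frac{N\varepsilon}w.
$$

*Proof.* The left side is $1-w\operatorname{Im}\mathbf E\langle e,G_\varepsilon(E_0+iw)e\rangle$. By (2.1) and (3.2), the $s$ derivative of $\mathbf E\langle e,G_se\rangle$ is $O(w^{-2})$. Its value at $s=0$ is $i/w+O(N\varepsilon/w^2)$. $\square$

### 5.1 The Laplace transform

**Lemma 5.2.** *For $\zeta=2\eta-i\omega$ with $|\omega|\le K\varepsilon/8$,*
$$
\Big|\int_0^\infty e^{-\zeta t'}(f-f^B)(t')\,dt'\Big|\lesssim\frac N{K\eta}.
$$

*Proof.* Put $z=E+\omega+i\eta$ and $z'=E+i\eta$. By the spectral theorem, the Laplace transform of $f$ is
$$
\frac1{2\pi}\int\mathbf E\operatorname{Tr}\big(OG_\varepsilon(z)YG_\varepsilon(z')^*\big)\,dE. \tag{5.1}
$$
By Lemma 5.1 and the Schwarz inequality, the region $|E-E_0|>K\varepsilon/2$ contributes $O(N/(K\eta))$.

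In the remaining region let $Z_s=\Gamma Y_1\Gamma'$, so that $\|Z_s\|_\infty\lesssim\|Y_1\|/\eta_s$. By Lemma 3.3, the drift of $Z_s$ is $\Gamma S[Z_s]\Gamma'$, up to an error $\prec\delta^4\|Y_1\|\eta_s^{-2}$ in sup norm. Moreover,
$$
(\Gamma S[Z_s]\Gamma')^\xi=\int\Phi(\alpha)\mathbf T^{\xi\alpha}Z_s^\alpha\,d\alpha.
$$
By Theorem 2.2, the function $y_s(\xi)=\mathbf E\int e^{-ikx}Z_s^\xi(x)\,dx$ therefore satisfies
$$
\partial_sy_s(\xi)-\int\Phi(\alpha)\Theta_s^{\xi\alpha}(k)\,y_s(\alpha)\,d\alpha\prec\frac{\langle\xi\rangle^2\delta^2}{\varepsilon\eta_s^2}.
$$

Let $F=A_\varepsilon(k)^{-1}b$. The maximum principle gives $\|F\|_\infty\lesssim1/\eta$, and the Laplace transform of $f^B$ is $\sum c_pF(v_p)$. Define
$$
b_s(p)=b(p)+2\pi(\varepsilon-s)\int\widehat\Phi(p-v)F(v)\,\mu(dv).
$$
Then $b_s=A_s(k)F$ on $\Sigma$, and $\int\langle\xi\rangle^2|\check b_s|\lesssim\eta_s/\eta$. In the derivative of $\int\check b_sy_s$ the main terms cancel, because
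$$
\int\check b_s(\xi)\,\Theta_s^{\xi\alpha}(k)\,d\xi=2\pi\int e^{-i\alpha v}F\,d\mu.
$$

Integrate in $s$, and use (3.1) to remove the outer cutoffs at $s=\varepsilon$. The integrand in (5.1) then equals
$$
\sum_p\frac{c_p\,b_0(p+k/2)\,\chi(p+k/2)\chi(p-k/2)}{\big((p+k/2)^2/2-z_0\big)\big((p-k/2)^2/2-\overline{z_0'}\big)}+O\Big(\frac\delta{\varepsilon\eta}\Big).
$$
The error integrates to $O(\delta K/\eta)$. In the main term we extend the $E$ integral to $\mathbb R$, at a cost $O(1/(K\eta))$. After integration, $1/2\pi$ times the reciprocal of the denominator becomes $(\zeta_0+ik\cdot p)^{-1}$. Replacing the momenta by $v_p$ costs $O(N\varepsilon/\eta)$. Since $b_0=(\zeta_0+ik\cdot v)F$ on $\Sigma$, the result is $\sum c_pF(v_p)$. $\square$

### 5.2 Slow variation in time

**Lemma 5.3.** *For $0\le h\le h_0:=N^{-41}/\eta$,*
$$
|f(t+h)-f(t)|+|f^B(t+h)-f^B(t)|\lesssim1/N.
$$

*Proof.* Let $\mathcal B=ik\cdot v+\varepsilon(\sigma_0-\mathcal G)$, so that $\|\mathcal B\|\lesssim N\varepsilon$. Lemma 2.1 and the Neumann series give $\|(\zeta+\mathcal B)^{-1}\|\lesssim N^3/|\zeta|$ for $\operatorname{Re}\zeta>0$. This bound extends to the sector $|\arg\zeta|\le\pi/2+cN^{-3}$. Cauchy's formula then gives
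$$
\|\mathcal Be^{-t'\mathcal B}\|\lesssim N^6/(t'+1/\varepsilon).
$$
Duhamel's formula around $ik\cdot v+\varepsilon\sigma_0$, with $\mathcal G:L^2\to L^\infty$, gives the same bound for $\|\partial_{t'}a^B_{t'}\|_\infty$. This settles $f^B$.

Put $w=N^3\varepsilon$. If $t\le N/\varepsilon$, then $h\le1/w$. By Lemma 5.1, the expected trace norm of $U(h)YU(h)^*-Y$ is $O(1/N)$, and we are done. Assume from now on that $t>N/\varepsilon$.

*Step 1: reduction to large frequencies.* Let $\theta$ be a smooth cutoff on the scale $w$, equal to one for $|E-E_0|\le w$ and to zero for $|E-E_0|\ge2w$. Put $\check\theta(u)=\frac1{2\pi}\int\theta(E)e^{iuE}dE$ and
$$
\mathcal U_s(t')=\frac1{2\pi i}\int\theta(E)e^{-it'E}G_s(E+i\eta)\,dE=\int_0^\infty\check\theta(u-t')\,e^{-iu(H_s-i\eta-(\varepsilon-s)m)}\,du.
$$
Let $O_1=\chi O\chi$ and $f_s(t')=\mathbf E\operatorname{Tr}(O_1\mathcal U_sY\mathcal U_s^*)$. The second formula for $\mathcal U_s$ has three consequences.

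- We have $|f_s|\lesssim1$ everywhere.
- For $s_1=\varepsilon-N/t$, we have $|f_{s_1}(t')|\lesssim1/N$ when $t'\ge t/2$.
- For $t\le t'\le2t$, we have $\mathcal U_\varepsilon(t')=e^{-\eta t'}U(t')\theta(H)+O(N^{-4})$.

Since $1-\chi=\beta(H-E_0-V_\varepsilon)$, we have $\|(1-\chi)\theta(H)\|\prec\lambda$. With Lemma 5.1, this gives $f_\varepsilon(t')=e^{-2\eta t'}f(t')+O(1/N)$ for $t\le t'\le2t$.

Write $G=G_s(E+i\eta)$, $G'=G_s(E'+i\eta)^*$ and $\varphi_s=\mathbf E\operatorname{Tr}(O_1GYG')$. Then
$$
f_s(t')=\frac1{4\pi^2}\iint\theta(E)\theta(E')e^{-it'(E-E')}\varphi_s\,dE\,dE'.
$$
Let $\Omega=N^{40}\eta$, and let $\iint'$ denote integration against $\theta(E)\theta(E')$ over $|E-E'|\ge\Omega/2$. We shall prove
$$
\iint'|\partial_s\varphi_s|\lesssim N^{-2}/\eta_s,\qquad s_1\le s\le\varepsilon. \tag{5.2}
$$

Let $\vartheta$ be a Schwartz function whose Fourier transform equals one on $[-\frac12,\frac12]$ and vanishes outside $[-1,1]$. Put $\vartheta_\Omega=\Omega\vartheta(\Omega\,\cdot)$. By (5.2), $f_s-\vartheta_\Omega*f_s$ changes by $O(1/N)$ between $s=s_1$ and $s=\varepsilon$. At $s=s_1$ it is $O(1/N)$ for $t'\ge t$. Finally, $\vartheta_\Omega*f_\varepsilon$ has Lipschitz constant $O(\Omega)$, and $\Omega h_0=1/N$. So (5.2) implies the lemma.

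*Step 2: the drift terms.* By (2.1), $\partial_s\varphi_s$ is the expectation of
$$
\operatorname{Tr}\big(O_1G(S[G]-m)GYG'\big)+\operatorname{Tr}\big(O_1GYG'(S[G']-\bar m)G'\big)+\operatorname{Tr}\big(S[G'O_1G]\,GYG'\big). \tag{5.3}
$$
As operators, $\int\theta(E')|G'|\,dE'\lesssim\log(w/\eta)\lesssim N$. Hence, for $Q_1,Q_2$ independent of $E'$,
$$
\int\theta(E')|\operatorname{Tr}(Q_1G'Q_2)|\,dE'\lesssim N\|Q_1\|_2\|Q_2\|_2.
$$
Take $Q_1=(S[G]-m)GY$ and $Q_2=O_1G$. By Lemma 3.3, the first term of (5.3) contributes
$$
\prec w\,\delta^4\|Y_1\|\,|\Lambda|/\eta_s\prec\delta^4/\eta_s
$$
to (5.2). The second term is symmetric.

*Step 3: the last term.* By the Schwarz inequality, it suffices to show for $\|B\|\le1$ that
$$
\iint'\big\|(G\chi B\chi G')^\alpha\big\|_2^2\lesssim\langle\alpha\rangle^4N^{-2}\varepsilon|\Lambda|/\eta_s, \tag{5.4}
$$
and the same with $G,G'$ exchanged. By (3.6), $G\chi$ is a local operator times $\Gamma+\beta\chi$, with a dominating measure independent of $E$. Terms containing $\beta\chi$ have sup norm $\lesssim\eta_s^{-1/2}$ and contribute $O(w^2|\Lambda|/\eta_s)$. So we need only treat $\Gamma B\Gamma'$.

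Let $w'=N^8\varepsilon$, and let $P$ be the spectral projection of $H_s$ onto $|E-E_0|\le w'$. Theorem 2.2 at $E_0+iw'$ shows that $\operatorname{Tr}\chi P\chi\lesssim w'|\Lambda|$, and that the rows of $\chi G(1-P)\chi$ have squared norm $\lesssim1/w'$. So terms containing $1-P$ contribute
$$
\lesssim w^2|\Lambda|/(w'\eta_s)=N^{-2}\varepsilon|\Lambda|/\eta_s.
$$

The remaining term is $\chi D_1^{1/2}XD_2^{1/2}\chi$, where $D_1=|G|P$ and $D_2=|G'|P$. Up to unitary factors, $X=D_1^{1/2}\chi B\chi D_2^{1/2}$. Thus
$$
\iint'\|X\|_2^2\lesssim N^2w'|\Lambda|.
$$
The map $X\mapsto(\chi D_1^{1/2}XD_2^{1/2}\chi)^\alpha$, composed with its adjoint, has kernel
$$
(\chi D_1\chi)(x+\alpha,y+\alpha)\,(\chi D_2\chi)(y,x). \tag{5.5}
$$
This operator is monotone in $D_1$ and in $D_2$. By the spectral theorem,
$$
D_1\lesssim\int_{|E_1-E_0|\le2w'}\frac{\operatorname{Im}G_s(E_1+i\eta)}{|E-E_1|+\eta_s}\,dE_1,
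$$
and similarly for $D_2$, with a variable $E_2$.

For two such imaginary parts, (5.5) is the real part of the kernel of $\frac12(\mathbf T^{\alpha\alpha}-\mathbf T_+^{\alpha\alpha})$. By Theorem 2.2 and Lemma 2.1(1), its norm is
$$
\lesssim\frac{\langle\alpha\rangle^4\delta^2}{\eta_s}+\frac{N^{24}}{|E_1-E_2|+\eta_s}.
$$
One of the distances $|E-E_1|$, $|E_1-E_2|$, $|E_2-E'|$ is at least $\Omega/6$. Integrating in $E_1,E_2$, we bound the norm of (5.5) by $\langle\alpha\rangle^4N^2(\delta^2/\eta_s+N^{24}/\Omega)$. Since $\eta_s\lesssim N\eta$, the contribution to (5.4) is
$$
\lesssim\langle\alpha\rangle^4N^{12}\big(\delta^2+N^{-15}\big)\,\varepsilon|\Lambda|/\eta_s.
$$
This proves (5.4), and hence (5.2). $\square$

*Proof of Proposition 2.3.* Let $q(t')=\mathbf 1_{t'\ge0}\,e^{-2\eta t'}(f-f^B)(t')$ and $\Omega'=N/h_0=N^{42}\eta$. By Lemma 5.3,
$$
(\vartheta_{\Omega'}*q)(t+h_0/2)=q(t)+O(1/N).
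$$
By Lemma 5.2 and Fourier inversion, the left side is $\lesssim\Omega'N/(K\eta)=N^{-57}$. Since $\eta t\le1$, the claim follows. $\square$

## 6. The Wigner Transform in Infinite Volume

We return to (1.1). Almost surely $V$ is smooth and grows at most linearly, so $H$ is essentially self-adjoint on $C_c^\infty$ by the Faris–Lavine theorem [RS, Theorem X.38]. Let $U=e^{-itH}$ with $t\le e^N/\varepsilon$. By stationarity, $e^{ikx}\mathbf E\,U^*OU$ is a Fourier multiplier. Hence there is a function $a_t$, bounded by one, such that
$$
\mathbf E\langle U\psi',OU\psi\rangle=\int a_t(k,v)\,\overline{\widehat{\psi'}(v-k/2)}\,\widehat\psi(v+k/2)\,dv. \tag{6.1}
$$
Let $\theta_L(x)=L^{-d/4}\theta_1(x/\sqrt L)$, where $\theta_1\in C_c^\infty$ is real, even and normalized in $L^2$. Put $\tilde a_t(k,\cdot)=|\widehat\theta_L|^2*a_t(k,\cdot)$.

**Lemma 6.1.** *For all real $k$ with $|k|\le N\varepsilon$,*
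$$
\int_{|v^2/2-E_0|\le\varepsilon/2}|\tilde a_t(k,v)-a_t^B(k,v)|\,dv\lesssim\varepsilon/N.
$$

*Proof.* Write $V=\phi*\mathsf w$ with a spatial white noise, and build the periodic potential from the same noise in $[-L/2,L/2]^d$. On $\operatorname{supp}\theta_L$ the two potentials differ by $O(L^{-n})$, in sup norm and in every moment, for every $n$.

Choose $k'\in2\Lambda^*$ with $|k'|\le|k|$, and $p\in\Lambda^*$, within $O(1/L)$ of $k$ and $v$. Let $\varphi_\pm$ be the periodic solutions with data $e^{i(p\pm k'/2)x}$. Stationarity and energy conservation give $\mathbf E|\varphi_\pm(x)|^2=1$ and $\mathbf E|\nabla\varphi_\pm(x)|^2\prec1$. Duhamel's formula for $\theta_L\varphi_\pm$ therefore yields
$$
\mathbf E\big\|U(\theta_Le^{i(v\pm k/2)x})-\theta_L\varphi_\pm(t)\big\|_2^2\prec(1+t)^2/L.
$$
Commuting $O$ with $\theta_L$ and replacing $k$ by $k'$ costs $O(L^{-1/2})$. By (6.1) and stationarity on the torus,
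$$
\tilde a_t(k,v)=a_t^\Lambda(k',p)+O(L^{-1/4}).
$$

The function $a_t^B$ is Lipschitz in $k$ and in the direction of $v$, with constant $C(1+t)$. This follows from Duhamel's formula and rotation covariance. So Proposition 2.3 gives the claim with $a_t^B(k,v_0v/|v|)$ in place of $a_t^B(k,v)$.

Now apply this bound to two energies at distance at most $\varepsilon/2$. Their shells overlap in a shell of width at least $\varepsilon/2$. Hence the corresponding functions $a_t^B$ differ by $O(1/N)$ in $L^1(S^{d-1})$. This allows us to replace $v_0v/|v|$ by $v$. $\square$

*Proof of Theorem 1.1.* Let $t=T/\varepsilon$ with $T\le e^N$. Write $J(X,v)=\int e^{-i\xi X}j(\xi,v)\,d\xi$ and $k=\varepsilon\xi/r$. Denote the quantity inside the absolute value in (1.3) by $\operatorname{Err}(\psi_0,J)$. Since $\|\widehat W(k,\cdot)\|_1\le1$ and the Boltzmann evolution contracts $L^1$,
$$
|\operatorname{Err}(\psi_0,J)|\le2\int\sup_v|j(\xi,v)|\,d\xi. \tag{6.2}
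$$

Apply (6.1) with $b=j(\xi,\cdot)$, whose norm decays rapidly in $\xi$. We use $\langle\psi,O\psi\rangle=\int b\,\widehat W(k,\cdot)+O(|k|)$ and $\|\nabla_v\widehat W_0\|_1\lesssim1/\varepsilon$. The second bound lets us replace $a_t$ by $\tilde a_t$. We obtain
$$
\operatorname{Err}(\psi_0,J)=\int_{|\xi|\le N}d\xi\int(\tilde a_t-a_t^B)(k,v)\,\widehat W_0(k,v)\,dv+O(1/N).
$$

For $\mathsf R\in SO(d)$ let $\psi_0^{\mathsf R}(x)=\psi_0(\mathsf Rx)$. Let $n(\varrho)$ be the mean of $|\widehat\psi_0|^2$ over the sphere of radius $\varrho$. The average of $|\widehat W_0(k,v)|$ over the rotated data is at most $n(|v+k/2|)+n(|v-k/2|)$. The assumptions on $\psi_0$ give
$$
\int(n+\varepsilon|n'|)\,d\varrho\lesssim1.
$$
So the suprema of $n(|v\pm k/2|)$ over consecutive shells of width $\varepsilon$ have sum $\lesssim\langle\xi\rangle/\varepsilon$. Lemma 6.1 yields
$$
\int_{SO(d)}|\operatorname{Err}(\psi_0^{\mathsf R},J)|\,d\mathsf R\lesssim1/N.
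$$

The law of $V$ and the equation (1.2) are rotation invariant. Rotating $\psi_0$ is thus equivalent to rotating $J$. By (6.2),
$$
|\operatorname{Err}(\psi_0^{\mathsf R},J)-\operatorname{Err}(\psi_0,J)|\lesssim\|\mathsf R-1\|.
$$
Averaging over $\|\mathsf R-1\|\le\alpha$, a set of measure $\gtrsim\alpha^{d^2}$, gives
$$
|\operatorname{Err}(\psi_0,J)|\lesssim\alpha+\alpha^{-d^2}/N.
$$
Take $\alpha=N^{-1/(d^2+1)}$. This proves (1.3) with $c=\kappa/(100(d^2+1))$. $\square$

*Proof of Corollary 1.2.* The measures $|\widehat\psi_0|^2dv$ converge weakly to the image of $|h|^2dX$ under $\nabla S$. So, with an arbitrarily small $L^2$ error, we may cut $\widehat\psi_0$ off smoothly to a compact subset of $\{|v|>v_*\}$. Theorem 1.1 then applies. Since $T\to\infty$, the function $\widehat W_0(\varepsilon\xi/\sqrt T,\cdot)$ has the same weak limit as $|\widehat\psi_0|^2$.

On each sphere, $0$ is a simple isolated eigenvalue of $\sigma_0-\mathcal G\ge0$. Second order perturbation theory gives
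$$
e^{-T(\sigma_0-\mathcal G+i\xi\cdot v/\sqrt T)}\,b\to e^{-D\xi^2}b^\circ
$$
in $L^2$, locally uniformly in the radius. By Duhamel's formula and $\mathcal G:L^2\to L^\infty$, the convergence is uniform on the sphere. Integrating in $v$ and $\xi$ completes the proof. $\square$

## Appendix

We use the bound
$$
\int\frac{\mu(dv)}{|c+k\cdot v|+\varepsilon}\lesssim(\varepsilon|k|)^{-1/2},\qquad c\in\mathbb R. \tag{A.1}
$$
It follows from $\mu\{|c+k\cdot v|\le a\}\lesssim(a/|k|)^{1/2}$.

*Proof of Lemma 2.1.* The quadratic form of $\sigma_0-\mathcal G$ is
$$
\pi\iint\widehat\Phi(v-v')|F(v)-F(v')|^2d\mu\,d\mu.
$$
Since $v_0>v_*$, the kernel is positive for an open set of angles between $v$ and $v'$. So the form vanishes only on constants. As $\mathcal G$ is compact and continuous in $v_0$, there is a uniform spectral gap.

Rescale so that $\varepsilon=1$, and normalize $\mu$. Let $A_\perp$ be the compression of our operator to functions of mean zero. It is complex symmetric, with $\operatorname{Re}A_\perp\gtrsim1$ and $\|A_\perp\|\lesssim M+|k|$. Put
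$$
\varphi=A_\perp^{-1}(k\cdot v),\qquad a=\|\varphi\|_2,\qquad\mathcal D=\zeta+(k\cdot v,\varphi).
$$
Eliminating $F^\perp$ gives
$$
\mathcal DF^\circ=g^\circ-i(\varphi,g^\perp),\qquad F^\perp=A_\perp^{-1}g^\perp-iF^\circ\varphi.
$$
Moreover,
$$
\frac{|k|}{M+|k|}\lesssim a\lesssim|k|,\qquad\operatorname{Re}\mathcal D\gtrsim a^2,\qquad|\mathcal D-\zeta|\lesssim k^2.
$$
These bounds imply $|\mathcal D|\gtrsim M^{-3}Z$ and $a\lesssim|\mathcal D|^{1/2}$. Since $Z\le M$, parts 1 and 2 follow by substitution. For part 3 write
$$
F=(\zeta+s\sigma_0+ik\cdot v)^{-1}(g+s\mathcal GF).
$$
The second factor has sup norm $\lesssim M^3\|g\|_\infty$ by part 1, and we apply (A.1). $\square$

*Proof of Lemma 3.2.* Sums over $\Lambda^*$ may be replaced by integrals. The errors are $O(\lambda^{-C}/L)$, times the weights of the shifts.

In polar coordinates, $\Gamma_0(x+\alpha,x)$ is the Cauchy transform at $z_0$ of a compactly supported function with $C^2$ norm $\lesssim\langle\alpha\rangle^2$. Since $|z_0-E_0|\prec\varepsilon$, the first claim follows. The decay of $\widehat\mu$ gives the bound $\prec\langle\alpha\rangle^{-(d-1)/2}$ for the kernel on $\mathbb R^d$. Integration by parts gives rapid decay for $|\alpha|\ge\lambda^{-C}$. This proves the second claim.

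At $s=0$ the operator $\mathbf T^{\xi\xi'}$ is the multiplier
$$
(2\pi)^{-d}\int\frac{e^{ip(\xi-\xi')}\chi(p)^2\chi(p-k)^2\,dp}{(p^2/2-z_0)\big((p-k)^2/2-\overline{z_0'}\big)}.
$$
For $|k|\ge\lambda^{3/2}$, both this multiplier and $\Theta^{\xi\xi'}(k)$ are $\prec\lambda^{-7/4}$ by (A.1).

For $|k|\le\lambda^{3/2}$ put $e=p^2/2-E_0$. The region $|e|>\lambda$ contributes $\prec\lambda^{-1}$. In the rest, replace $p$ by its projection $v\in\Sigma$ in the numerator and in the Jacobian, and replace $(p-k)^2/2$ by $E_0+e-k\cdot v$. The error is $\prec\langle\xi\rangle\langle\xi'\rangle\lambda^{-3/2}$. Extending the $e$ integral to $\mathbb R$ gives
$$
2\pi\int\frac{e^{iv(\xi-\xi')}\,\mu(dv)}{\zeta_0+ik\cdot v}=\Theta^{\xi\xi'}(k).
$$
For $\mathbf T_+$ both poles lie in the same half plane, and this integral vanishes. Thus all unstarred errors are $\prec\langle\xi\rangle\langle\xi'\rangle\lambda^{1/5}/\varepsilon$, for every real $k$.

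The third derivatives in $k$ of both multipliers are $\prec\varepsilon^{-4}$. By interpolation, the derivatives of order $j\le2$ of their difference are
$$
\prec\langle\xi\rangle\langle\xi'\rangle\lambda^{1/15}\varepsilon^{-1-j}.
$$
The starred blocks are obtained by subtracting the value at $k=0$, and the block $**$ is even in $k$. They therefore gain the factors $\min(1,|k|/\varepsilon)$ and $\min(1,|k|/\varepsilon)^2$, respectively. Since $\lambda^{1/15}=\delta^4$ and $1/\varepsilon\prec\ell_0$, the last claim follows. $\square$

## References

[AEK] O. Ajanki, L. Erdős, T. Krüger: Stability of the matrix Dyson equation and random matrices with correlations. Probab. Theory Related Fields **173** (2019).

[BDH] A. Black, R. Drogin, F. Hernández: Self-consistent equations and quantum diffusion for the Anderson model. arXiv:2506.06468.

[DY] S. Dubova, K. Yang: Quantum diffusion and delocalization in one-dimensional band matrices via the flow method. arXiv:2412.15207.

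[DYYY1] S. Dubova, K. Yang, H.-T. Yau, J. Yin: Delocalization of two-dimensional random band matrices. arXiv:2503.07606.

[DYYY2] S. Dubova, F. Yang, H.-T. Yau, J. Yin: Delocalization of non-mean-field random matrices in dimensions $d\ge3$. arXiv:2507.20274.

[EKYY] L. Erdős, A. Knowles, H.-T. Yau, J. Yin: Delocalization and diffusion profile for random band matrices. Commun. Math. Phys. **323** (2013).

[ESY] L. Erdős, M. Salmhofer, H.-T. Yau: Quantum diffusion of the random Schrödinger evolution in the scaling limit. Acta Math. **200** (2008), 211–277; Part II, Commun. Math. Phys. **271** (2007).

[EY] L. Erdős, H.-T. Yau: Linear Boltzmann equation as the weak coupling limit of a random Schrödinger equation. Comm. Pure Appl. Math. **53** (2000), 667–735.

[F] H. Fu: Quantum diffusion and the block-size crossover in the block Anderson model. arXiv:2611.00598.

[H] F. Hernández: Quantum diffusion via an approximate semigroup property. arXiv:2206.12998.

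[LY] X. Lai, F. Yang: Localization lengths for two-dimensional random band matrices: exponential lower bounds. arXiv:2609.24426.

[N] J. Nash: Continuity of solutions of parabolic and elliptic equations. Amer. J. Math. **80** (1958).

[O1] OpenAI: Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three. Preprint, github.com/openai/math (2026).

[O2] OpenAI: Pure-point spectrum for the two-dimensional Anderson model at every positive disorder. Preprint, github.com/openai/math (2026).

[RS] M. Reed, B. Simon: *Methods of Modern Mathematical Physics II.* Academic Press (1975).

[S] H. Spohn: Derivation of the transport equation for electrons moving through random impurities. J. Stat. Phys. **17** (1977), 385–412.

[SSW] W. Schlag, C. Shubin, T. Wolff: Frequency concentration and localization lengths for the Anderson model at small disorders. J. Anal. Math. **88** (2002).

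[SW] P. von Soosten, S. Warzel: Random characteristics for Wigner matrices. Electron. Commun. Probab. **24** (2019).

[YY] H.-T. Yau, J. Yin: Delocalization of one-dimensional random band matrices. arXiv:2501.01718.
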